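\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title[Prime clusters in number fields]{Prime clusters with the Hardy--Littlewood frequency in number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
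The Maynard--Tao theorem in a number field gives infinitely many translates of a long admissible tuple that contain $m$ primes. We show that in every number field of large enough degree these translates occur with the order of magnitude predicted by Hardy and Littlewood. The required length of the tuple does not depend on the field, and $527$ entries suffice for three primes. As the length grows, we obtain a lower bound with the conjectured constant.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $K$ be a number field of degree $d$ and unit rank $r$. An element of $\OK$ is \emph{prime} if the ideal it generates is a nonzero prime ideal. A tuple of distinct elements of $\OK$ is \emph{admissible} if it misses a residue class modulo each prime ideal. The prime $k$-tuples conjecture takes the following form in $K$.

\begin{conjecture}
If $\HH=(h_1,\dots,h_k)$ is admissible, then $\alpha+h_1,\dots,\alpha+h_k$ are simultaneously prime for infinitely many $\alpha\in\OK$.
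\end{conjecture}

For $K=\mathbb{Q}$, approximations to this were proved by Zhang \cite{Zhang} and by Maynard \cite{Maynard} and Tao. Castillo, Hall, Lemke Oliver, Pollack, and Thompson \cite{CHLPT} carried the Maynard--Tao method over to all number fields.

\begin{theorem*}[Castillo--Hall--Lemke Oliver--Pollack--Thompson]
For each $m\ge2$ there is a $k_0(m,K)$ such that every admissible tuple with at least $k_0(m,K)$ entries has infinitely many translates containing $m$ or more primes.
\end{theorem*}

We improve two features of this theorem. The first is the size of $k_0$. If $K$ has $r_2>0$ complex places, the value in \cite{CHLPT} is roughly $\exp((2r_2+5)(m-1))$. The strongest numerical results concern $\mathbb{Q}$. There Polymath \cite{Polymath} obtained $k_0(2)=50$, Stadlmann \cite{Stadlmann} obtained $k_0(2)=49$, and Lewulis \cite{Lewulis} obtained $k_0(3)=3438$; further announced improvements are listed in \cite{Lewulis}. For imaginary quadratic fields, see \cite{Vatwani,Shiu}.

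The second is the number of translates. A sieve in $k$ dimensions finds only translates whose entries are all almost prime. It therefore yields a proportion $(\log X)^{-k}$ of all translates \cite{MaynardDense,Pintz}, while the truth should be $(\log X)^{-m}$, and $k$ is exponential in $m$. Sawin and Shusterman \cite{SS} proved the twin prime asymptotic in $\mathbb{F}_q[t]$ for suitable $q$, but we know of no lower bound of the expected order in the literature for any number field.

We count integers by height. Put
\[
A(X):=\Big\{\alpha\in\OK:\ \prod_{\sigma\colon K\hookrightarrow\mathbb{C}}\max(1,|\sigma\alpha|)\le X\Big\},
\]
so that $|A(X)|\asymp X(\log X)^r$. For $K=\mathbb{Q}$, this is the set of integers in $[-X,X]$.

\begin{theorem}\label{thm:main}
Let $m\ge2$. There are integers $k_0(m)$ and $r_0(m)$, independent of $K$, with the following property. If $r>r_0(m)$ and $\HH$ is an admissible $k$-tuple in $\OK$ with $k\ge k_0(m)$, then for all large $X$,
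\[
\#\{\alpha\in A(X):\text{at least $m$ of }\alpha+h_1,\dots,\alpha+h_k\text{ are prime}\}\asymp_{K,\HH}\frac{|A(X)|}{(\log X)^m}.
\]
We may take $k_0(2)=9$, $k_0(3)=527$, and $k_0(m)\ll e^{4m}$.
\end{theorem}

\begin{remark}
The proof gives $r_0(2)=12$, $r_0(3)=320$, and $r_0(m)=2^{2^m-1}k_0(m)$ for $m\ge4$. Since $r\ge d/2-1$, the theorem covers every field of large enough degree, whatever its signature.
\end{remark}

\begin{corollary}\label{cor:triples}
If $[K:\mathbb{Q}]\ge644$, there are infinitely many triples of distinct primes $\alpha_1,\alpha_2,\alpha_3\in\OK$ with $|\sigma(\alpha_i-\alpha_j)|\le4098$ for all $i,j$ and all embeddings $\sigma$.
\end{corollary}

For comparison, the best bound reported in \cite{Lewulis} for three rational primes is $20370$.

We next consider the constant in the lower bound. Write $c_K$ for the residue of $\zeta_K$ at $1$, and $|\w|$ for the norm of an ideal $\w$. For a finite set $S\subset\OK$, let $\pi(X;S;\w,v)$ count the $\alpha\in A(X)$ with $\alpha\equiv v\pmod{\w}$ such that $\alpha+h$ is prime for every $h\in S$.

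\begin{theorem}\label{thm:sharp}
Let $m\ge2$ and $r>(2m-1)2^{2^m-2}$. Let $\HH$ be an admissible $k$-tuple with $k\ge m$. For all large $w$ there is a squarefree ideal $\w$, divisible by every prime ideal of norm at most $w$, such that the following holds. If each $v+h_i$ is coprime to $\w$ and $X$ is large, then
\[
\binom km^{-1}\sum_{\substack{S\subseteq\HH\\|S|=m}}\pi(X;S;\w,v)\ \ge\ \Big(1-\frac{C_m}{k}\Big)\frac{|A(X)|}{|\w|}\Big(\frac{|\w|}{c_K\varphi(\w)\log X}\Big)^m .
\]
Here $C_m$ depends only on $m$.
\end{theorem}

The Hardy--Littlewood heuristic predicts the right side, with $1-C_m/k$ replaced by the part of the singular series prime to $\w$. That part tends to $1$ as $w\to\infty$, so the leading constant $1$ should be best possible. Averaging over tuples removes the modulus. We then obtain, in regions of fixed size, the lower bound predicted by Gallagher's Poisson model \cite{Gallagher}.

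\begin{corollary}\label{cor:poisson}
Let $m$ and $r$ be as in Theorem \ref{thm:sharp}, and let $\eps>0$. Let $\mathcal{B}$ be the set of $h\in\OK$ with $|\sigma h|\le Y$ for all $\sigma$, where $Y$ is fixed and large in terms of $K,m,\eps$. For all large $X$,
\[
\frac1{|A(X)|}\sum_{\alpha\in A(X)}\binom{\#\{\text{primes in }\alpha+\mathcal{B}\}}{m}\ \ge\ \frac{1-\eps}{m!}\Big(\frac{|\mathcal{B}|}{c_K\log X}\Big)^m .
\]
\end{corollary}

\begin{remark}
These results fall short of the conjecture. We cannot prescribe which $m$ entries are prime, we prove no upper bound with the sharp constant, and the method says nothing about fields of small unit rank.
\end{remark}

Our starting point is that multiplication by a unit $u$ preserves primes. We may therefore count the patterns $x+uh_1,\dots,x+uh_k$ on average over about $(\log X)^r$ units. This set is very sparse, and we use no additive structure in it. Nevertheless, a suitable sequence of applications of the Cauchy--Schwarz inequality (Lemma \ref{lem:cs}) shows that sieve weights on some entries of the pattern do not correlate with primes on the others.

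Several ideas are borrowed. The use of a pseudorandom majorant comes from Green and Tao \cite{GT}, and was extended to number fields in \cite{KMMSY}. Differences ranging over an interval of polylogarithmic length were treated by Tao and Ziegler \cite{TZ} and Shao \cite{Shao}. We construct models by duality, following Gowers \cite{Gowers} and Reingold, Trevisan, Tulsiani, and Vadhan \cite{RTTV}, and we replace one function at a time, as do Conlon, Fox, and Zhao \cite{CFZ}.

Section \ref{sec:method} develops the method and proves Theorems \ref{thm:main} and \ref{thm:sharp}. The corollaries are deduced in Section \ref{sec:app}.

\section{The method of averaging over units}\label{sec:method}

In Section \ref{subsec:dict} we translate the problem to a finite abelian group. Section \ref{subsec:sieve} proves two lower bounds in that setting, and Section \ref{subsec:final} returns to $A(X)$.

\subsection{The dictionary}\label{subsec:dict}

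Fix $K$, $k$, and fundamental units $\gamma_1,\dots,\gamma_r$. Write $[k]=\{1,\dots,k\}$, and let $\E$ denote the average over a finite set. Let $n_\p$ be the order of the subgroup of $(\OK/\p)^\times$ generated by the $\gamma_i$. For a large integer $w$, put
\[
Q:=(w!)^w,\qquad \w:=\prod_{n_\p\mid Q}\p,\qquad \Gamma:=\langle\gamma_1^Q,\dots,\gamma_r^Q\rangle .
\]
The product is finite, since its factors divide $\gamma_1^Q-1$, and it includes all primes of norm at most $w$. Every element of $\Gamma$ is $1$ modulo $\w$. Set
\[
Z:=e^{\sqrt{\log X}},\qquad U:=\{u\in\Gamma:|\sigma u|\le X^{1/d}/Z\text{ for all }\sigma\},\qquad B:=c_K\frac{\varphi(\w)}{|\w|}\log X .
\]
By the unit theorem, $|U|\asymp_K(Q^{-1}\log X)^r$ for large $X$.

Let $\psi(\p):=(\log|\p|)^C/|\p|$, where $C$ is large in terms of $r$, and for $\Delta\ne0$ let
\[
\Psi(\Delta):=\sum_{\p\mid\Delta,\ \p\nmid\w}\psi(\p).
\]
A $k$-tuple $\HH$ of distinct integers of $K$ is \emph{regular} if $\Psi(h_i-h_j)\le w^{-1/2}$ for all $i\ne j$. Any given tuple is regular once $w$ is large. Throughout this section $\HH$ is regular, and $v\in\OK$ is such that each $v+h_i$ is coprime to $\w$. Such a $v$ exists if $\HH$ is admissible.

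Let $\Pi$ be a fundamental parallelepiped for the lattice $\w\subset K\otimes\mathbb{R}$. A \emph{cell} is a set
\[
\CC=\w\cap N(y+\Pi),\qquad N=\lfloor\tau X^{1/d}\rfloor,
\]
where $\tau>0$ and $y$ are fixed and the norm does not vanish on the closure of $y+\Pi$. All conjugates of all elements of $\CC$ have size $\asymp X^{1/d}$. We identify $\CC$ with the group $G:=\w/N\w$. Norms and inner products on $G$ refer to the uniform probability measure. For a function $g$ on $\OK$ and $i\in[k]$, define
\[
g^{(i)}(x):=g(x+v+h_i)\quad(x\in\CC),\qquad s_i(u):=(u-1)h_i\in\w\quad(u\in U).
\]
If $x+s_i(u)$ lies in $\CC$, then $g^{(i)}(x+s_i(u))=g(x+v+uh_i)$. Otherwise we say that \emph{wraparound} occurs.

We always let $X\to\infty$ first and $w\to\infty$ afterwards. Thus $o(1)$ denotes a quantity whose absolute value has upper limit at most $\eta(w)$ as $X\to\infty$, where $\eta(w)\to0$ and $\eta$ does not depend on $\HH$, $v$, or the cell. Implied constants may depend on $K$, $k$, and any fixed test functions. They may depend on $w$, $\HH$, $v$, and the cell only when we write $\ll_*$ or $O_*$. For example, for each $u\in U$, wraparound affects a proportion $O_*(1/Z)$ of all $x$.

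Let $f$ be $B$ times the indicator function of the primes. Mitsui's theorem \cite{Mitsui}, in the form stated for convex sets in \cite{Kai}, says the following. In the dilate by $N$ of a fixed convex body, the sum of $\log|\mathrm{N}\pi|$ over primes $\pi$ in a fixed reduced class modulo $\w$ is asymptotic to $(c_K\varphi(\w))^{-1}$ times the number of integers in the dilate. Hence $\E f^{(i)}\to1$ as $X\to\infty$. For $S\subseteq[k]$, put
\[
\rho(S):=\E_{x\in G}\,\E_{u\in U}\prod_{i\in S}f^{(i)}(x+s_i(u)),
\]
and let $\rho_j$ be the average of $\rho(S)$ over $|S|=j$. Then $\rho_0=1$ and $\rho_1=1+o(1)$.

Finally we introduce the weights. For a smooth, compactly supported $\chi\colon\mathbb{R}\to\mathbb{R}$, let
\[
\beta_\chi(\alpha):=\sum_{\dd\mid\alpha}\mu(\dd)\chi\Big(\frac{\log|\dd|}{\log X}\Big).
\]
A \emph{sieve weight} is a function $\omega=B\beta_\chi\beta_{\tilde\chi}$. Its \emph{mean} is $\bar\omega:=\int_0^\infty\chi'\tilde\chi'$. It has \emph{level} $a+\tilde a$ if $\chi$ and $\tilde\chi$ vanish to the right of $a>0$ and $\tilde a>0$, respectively. A \emph{majorant} is a weight $\nu=B\beta_\chi^2$ of mean $1$ with $\chi(0)\ne0$. If $\nu$ has level $\theta<1$, then $\nu(\alpha)=B\chi(0)^2$ whenever $\alpha$ has no prime factor of norm at most $X^{\theta/2}$. Taking $\chi$ nearly linear on $[0,\theta/2]$, we find for each $\eps>0$ a majorant of level $\theta$ with
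\begin{equation}\label{eq:major}
0\le f^{(i)}\le(2/\theta+\eps)\,\nu^{(i)}.
\end{equation}

\subsection{Sieve manipulations}\label{subsec:sieve}

This section proves two lower bounds for the $\rho_j$. The first says that they are almost logarithmically convex.

\begin{proposition}\label{prop:convex}
Let $1\le j<k$ and $r>(2j+1)2^{2^{j+1}-2}$. Then
\[
(k-j+1)\rho_j^2\le\rho_{j-1}\big((k-j)\rho_{j+1}+b_j\big)+o(1),
\]
where $b_j:=(4j-4)^{j-1}2^{2^{j+1}-1}$. In particular, $b_1=8$ and $b_2=512$.
\end{proposition}

For the second, recall Maynard's constant $M_k=\sup_F\sum_iJ_i(F)/I(F)$. Here $F$ runs over nonzero square-integrable functions supported on $\{t\in[0,1]^k:\sum t_i\le1\}$, we have $I(F)=\int F^2$, and $J_i(F)$ is the integral of $(\int F\,dt_i)^2$ over the remaining variables.

\begin{proposition}\label{prop:maynard}
Suppose that $m\ge2$, $M_k>4(m-1)$, and $r>2^{2^m-1}k$. Suppose also that every prime dividing a difference $h_i-h_j$ with $i\ne j$ divides $\w$. Then $\rho_m\ge c-o(1)$, where $c=c(K,k,m)>0$.
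\end{proposition}

We prepare for the proofs by computing correlations of sieve weights. The first lemma follows the Fourier-analytic calculation in \cite{Polymath}. Part (iii) is a version of an observation of Pintz \cite{Pintz}.

\begin{lemma}\label{lem:fixed}
Let $\omega_1,\dots,\omega_\ell$ be sieve weights of total level less than $1$, with $\ell<r$. Let $a_1,\dots,a_\ell\in\OK$ be coprime to $\w$, with conjugates $O_*(X^{1/d}/Z)$. The following hold uniformly in the $a_j$.
\begin{itemize}
\item[(i)] For fixed $q\ge1$, we have $\E_{x\in\CC}|\omega_j(x+a_j)|^q\ll_*(\log X)^q$.
\item[(ii)] If $\Delta:=\prod_{i<j}(a_i-a_j)\ne0$, then
\[
\E_{x\in\CC}\prod_j\omega_j(x+a_j)=\prod_j\bar\omega_j+O(\Psi(\Delta))+o(1).
\]
\item[(iii)] If every prime dividing $\Delta$ divides $\w$, the total level is less than $1/2$, and $0<\delta<1/2$, then
\[
\sum_{|\p_0|\le X^\delta}\Big|\E_{x\in\CC}\,1_{\p_0\mid x+a_1}\prod_j\omega_j(x+a_j)\Big|\ll\delta^2+o(1).
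\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $e^t\chi(t)=\int\hat\chi(\xi)e^{-i\xi t}d\xi$, with $\hat\chi$ rapidly decreasing, and put $z=(1+i\xi)/\log X$. Then $\chi(\log|\dd|/\log X)=\int\hat\chi(\xi)|\dd|^{-z}d\xi$, and
\[
\beta_\chi(\alpha)=\int\hat\chi(\xi)\prod_{\p\mid\alpha}(1-|\p|^{-z})\,d\xi .
\]

(i) Each factor has modulus at most $2$, and at most $1$ if $|\p|\le X^{1/(1+|\xi|)}$. The elements $x+a_j$ have norm $O_*(X)$, and each ideal is generated by $O_*(1)$ of them. The mean of the $2q$th power of the modulus of the product is therefore
\[
\ll_*\prod_{X^{1/(1+|\xi|)}<|\p|\ll_*X}\Big(1+\frac{4^q}{|\p|}\Big)\ll_*(1+|\xi|)^{4^q},
\]
by Mertens' theorem. H\"older's inequality gives $\E|\beta_\chi(x+a_j)|^{2q}\ll_*1$, and (i) follows.

(ii) Write $\omega_j=B\beta_{\chi_j}\beta_{\tilde\chi_j}$ and expand the divisor sums. Only divisors coprime to $\w$ occur. The resulting conditions on $x$ are either inconsistent or define one class modulo a squarefree $\q$ with $|\q|\le X^{1-c}$, for a fixed $c>0$. The lattice $\q\w$ has a fundamental domain of diameter $O_*(|\q|^{1/d})$. So this class contains a proportion $|\q|^{-1}(1+O_*(X^{-c/d}))$ of $\CC$, and the errors total $O_*(X^{-c/d}(\log X)^{O(1)})$. The main term is
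\begin{equation}\label{eq:fourier}
B^\ell\int\prod_{\p\nmid\w}E_\p\ \prod_j\hat\chi_j(\xi_j)\hat{\tilde\chi}_j(\tilde\xi_j)\,d\xi_j\,d\tilde\xi_j .
\end{equation}
Here $E_\p=1+O_\ell(|\p|^{-1-1/\log X})$ for all $\p$, and for $\p\nmid\Delta$,
\[
E_\p=1-\sum_j\big(|\p|^{-1-z_j}+|\p|^{-1-\tilde z_j}-|\p|^{-1-z_j-\tilde z_j}\big).
\]
The Euler product is $O((\log X)^{O(1)})$, so we may restrict to $|\xi_j|,|\tilde\xi_j|\le\sqrt{\log X}$. Put
\[
E_\p^*:=\prod_j\frac{(1-|\p|^{-1-z_j})(1-|\p|^{-1-\tilde z_j})}{1-|\p|^{-1-z_j-\tilde z_j}} .
\]
Then $|E_\p/E_\p^*-1|$ is at most $C|\p|^{-2}$ if $\p\nmid\Delta$, and at most $C|\p|^{-1}$ in all cases. Ordering the primes by norm, telescoping, and applying Mertens' theorem gives
\[
\prod_{\p\mid\Delta,\ \p\nmid\w}(1+C/|\p|)-1\ll\Psi(\Delta).
\]
Thus $\prod_{\p\nmid\w}E_\p=(1+O(w^{-1}+\Psi(\Delta)))\prod_{\p\nmid\w}E_\p^*$. The simple pole of $\zeta_K$ gives, as $X\to\infty$ and uniformly in our range,
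\[
B^\ell\prod_{\p\nmid\w}E_\p^*\sim\prod_j\frac{(1+i\xi_j)(1+i\tilde\xi_j)}{2+i\xi_j+i\tilde\xi_j}.
\]
Since $\chi'(t)=-\int\hat\chi(\xi)(1+i\xi)e^{-(1+i\xi)t}d\xi$, the $j$th factor integrates in \eqref{eq:fourier} to $\bar\omega_j$.

(iii) Primes $\p_0\mid\w$ contribute nothing. For the others, repeat the calculation with the extra condition $\p_0\mid x+a_1$. It replaces $E_{\p_0}$ by
\[
\frac{(1-|\p_0|^{-z_1})(1-|\p_0|^{-\tilde z_1})}{|\p_0|}\ll\frac{(1+|\xi_1|)(1+|\tilde\xi_1|)}{|\p_0|}\Big(\frac{\log|\p_0|}{\log X}\Big)^2 .
\]
As $|E_{\p_0}^*|\gg1$, the term indexed by $\p_0$ is $O(|\p_0|^{-1}(\log|\p_0|/\log X)^2)+O_*(|\p_0|^{-1}/\log X)$. Now sum over $\p_0$.
\end{proof}

To average $\Psi$ over units we need an estimate in the spirit of Romanoff \cite{Romanoff}. It is the reason for our choice of $Q$ and $\w$.

\begin{lemma}\label{lem:orders}
As $w\to\infty$, we have $\sum_{\p\nmid\w}\psi(\p)\gcd(n_\p,Q)/n_\p\to0$.
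\end{lemma}

\begin{proof}
The primes with $n_\p=n$ divide $\gamma_1^n-1$, so there are $O(n)$ of them. Their norms are $1$ modulo $n$, and each norm occurs at most $d$ times. Hence the sum of $\psi$ over them is $O((\log2n)^{C+1}/n)$.

Write $n=ab$ with $a=\gcd(n,Q)$. If $\p\nmid\w$, then $b\ge2$. With $\delta=1/\log w$, our sum is
\[
\ll\sum_{a,b}\frac{(\log2ab)^{C+1}}{ab^2}\ll(\log w)^{C+1}\sum_{a,b}a^{-1+\delta}b^{-3/2}.
\]
Suppose $b\le w$, and let $l$ be a prime factor of $b$. Then $a$ contains the full power of $l$ in $Q$, so $a\ge2^w$. Also,
\[
\sum_{a\mid Q}a^{-1+2\delta}\le\prod_{\substack{l\le w\\ l\text{ prime}}}(1-l^{-1+2\delta})^{-1}\ll(\log w)^{O(1)}.
\]
Treating $b\le w$ and $b>w$ separately, we obtain the bound $(\log w)^{O(1)}(2^{-w/\log w}+w^{-1/2})$.
\end{proof}

For a word $c\in[k]^n$ and $\mathbf u\in U^n$, write $s_c(\mathbf u):=s_{c_1}(u_1)+\dots+s_{c_n}(u_n)$.

\begin{lemma}\label{lem:forms}
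Let $\omega_1,\dots,\omega_\ell$ be sieve weights of total level less than $1$, with $\ell<r$. Let $c^1,\dots,c^\ell\in[k]^n$ be distinct words and let $i_1,\dots,i_\ell\in[k]$. Then
\[
\E_{x\in G}\,\E_{\mathbf u\in U^n}\prod_j\omega_j^{(i_j)}(x+s_{c^j}(\mathbf u))=\prod_j\bar\omega_j+o(1).
\]
\end{lemma}

\begin{proof}
Put $a_j=v+h_{i_j}+s_{c^j}(\mathbf u)$. By H\"older's inequality and Lemma \ref{lem:fixed}(i), ignoring wraparound costs $O_*(Z^{-1/2}(\log X)^\ell)$. So we may average $\prod_j\omega_j(x+a_j)$ over $x\in\CC$.

Consider $\Delta'=a_j-a_{j'}$ with $j\ne j'$. The two words differ in some position $l$, so
\[
\Delta'=(h_a-h_b)u_l+(\text{terms independent of }u_l),\qquad a\ne b.
\]
Thus $\Delta'=0$ with probability at most $1/|U|$. By Lemma \ref{lem:fixed}(i), such $\mathbf u$ contribute $O_*((\log X)^{\ell-r})$, which tends to $0$. By Lemma \ref{lem:fixed}(ii), it remains to show that $\E_{\mathbf u}1_{\Delta'\ne0}\Psi(\Delta')=o(1)$.

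Primes dividing $h_a-h_b$ contribute at most $w^{-1/2}$, by regularity. Since $\Delta'$ has $O(\log X)$ prime factors, those of norm greater than $(\log X)^4$ contribute $O(1/\log X)$. For any other $\p$, the condition $\p\mid\Delta'$ determines $u_l$ modulo $\p$ in terms of the other variables.

The exponent vectors of the elements of $U$ fill a proportion $\gg_K1$ of a cube of side $T\asymp_K Q^{-1}\log X$. Let $o_i$ be the index of $\langle\gamma_1^Q,\dots,\gamma_{i-1}^Q\rangle$ in $\langle\gamma_1^Q,\dots,\gamma_i^Q\rangle$ after reduction modulo $\p$. Then $o_1\cdots o_r=n_\p/\gcd(n_\p,Q)$. The class of $u_l$ determines its last exponent modulo $o_r$. Once that exponent is chosen, the previous one is determined modulo $o_{r-1}$, and so on. Hence a given class has probability
\[
\ll\prod_i\Big(\frac1{o_i}+\frac1T\Big)\ll\frac{\gcd(n_\p,Q)}{n_\p}+\frac1T .
\]
Multiply by $\psi(\p)$ and sum over $\p\nmid\w$ with $|\p|\le(\log X)^4$. The first term gives $o(1)$ by Lemma \ref{lem:orders}. The second gives $O((\log\log X)^{C+1}/T)$.
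\end{proof}

From now on $\nu$ denotes a majorant whose level $\theta_0$ is fixed and as small as we please. By \eqref{eq:major} we have $f^{(i)}\ll\nu^{(i)}$, so $\rho(S)\ll1$ for $|S|<r$.

We record a consequence of Lemma \ref{lem:forms}. Let $i\notin S$ and $2|S|+1<r$. Let $\omega_a$ ($a\in S$) be sieve weights of total level less than $1/2$, and put
\[
W(x):=\E_{u\in U}\prod_{a\in S}\omega_a^{(a)}(x+s_a(u)-s_i(u)).
\]
If $\theta_0$ is small enough, then
\begin{equation}\label{eq:conc}
\E_x\,(1+\nu^{(i)}(x))\Big(W(x)-\prod_{a\in S}\bar\omega_a\Big)^2=o(1).
\end{equation}
To see this, expand the square using variables $u_1,u_2$, and replace $x$ by $x+s_i(u_1)+s_i(u_2)$. Lemma \ref{lem:forms} then applies with the words $(i,i)$, $(a,i)$, and $(i,a)$.

The next lemma is the main step. It allows some of the functions in Lemma \ref{lem:forms} to be arbitrary.

\begin{lemma}\label{lem:cs}
Let $R_1,\dots,R_n\subseteq[k]$ and $t:=\sum_l(2^{|R_l|}-1)$. Let $\nu_*$ be a majorant of level $\theta$, and let $\mathcal W\subseteq[k]^n$. Suppose each $c\in\mathcal W$ carries a function $\phi_c\colon G\to\mathbb{R}$ of one of the following kinds, for some $i=i(c)$:
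\begin{itemize}
\item[(a)] $\phi_c=\nu_*^{(i)}-1$, and $c_l\notin R_l$ for every $l$;
\item[(b)] $\phi_c=\nu^{(i)}$ or $\phi_c=1+\nu^{(i)}$;
\item[(c)] $|\phi_c|\le1+\nu^{(i)}$, and $c_l\in R_l$ for some $l$.
\end{itemize}
Suppose exactly one word is of kind (a), that $2^t|\mathcal W|<r$, and that $2^t\theta+r\theta_0<1$. Then, uniformly in the functions of kind (c),
\[
\mathcal I:=\E_{x\in G}\,\E_{\mathbf u\in U^n}\prod_{c\in\mathcal W}\phi_c(x+s_c(\mathbf u))=o(1).
\]
\end{lemma}

\begin{proof}
We describe a step that lowers $t$ by one and applies with any number of words of kind (a). Choose $l$ and $b\in R_l$, and call $\{c\in\mathcal W:c_l=b\}$ the \emph{slice}. It contains no word of kind (a).

Substitute $x=y-s_b(u_l)$. The factors in the slice then do not depend on $u_l$. Bound their product by the product $\Omega$ of the corresponding functions $1+\nu^{(i)}$, and let $\Phi(u_l)$ be the product of the other factors. By Cauchy--Schwarz in $y$ and the variables other than $u_l$,
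\[
\mathcal I^2\le\E[\Omega]\cdot\mathcal I',\qquad\mathcal I':=\E\big[\Omega\,\Phi(u_l)\Phi(u_l')\big],
\]
where $u_l'\in U$ is a new variable. Lemma \ref{lem:forms} gives $\E[\Omega]\ll1$.

Now substitute $y=x+s_b(u_l)+s_b(u_l')$. Then $\mathcal I'$ has the same shape as $\mathcal I$, with position $l$ split into two positions. A word in the slice has $(b,b)$ in these positions and is now of kind (b). Any other word $c$ produces two words, having $(c_l,b)$ and $(b,c_l)$ in these positions, and both carry $\phi_c$. All of these words are distinct.

Give both new positions the set $R_l\setminus\{b\}$. If $c$ was of kind (a), then neither $c_l$ nor $b$ lies in this set, so both copies are of kind (a). Suppose $c$ was of kind (c) and outside the slice. Then either $c_l\in R_l\setminus\{b\}$, or $c_{l'}\in R_{l'}$ at some other position $l'$. In both cases the two copies are of kind (c). Finally, $2(2^{|R_l|-1}-1)=(2^{|R_l|}-1)-1$, so $t$ has dropped by one.

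After $t$ steps every set $R_l$ is empty, so no word of kind (c) remains. There are $2^t$ words of kind (a) and at most $2^t|\mathcal W|$ words in all. Expand the final product into products of majorants. By Lemma \ref{lem:forms}, each has average $1+o(1)$. The coefficients sum to $0$, because a factor $\nu_*^{(i)}-1$ is present. Hence $|\mathcal I|^{2^t}=o(1)$.
\end{proof}

A \emph{dual function of order $j$ at $i$} is a function
\[
D(x)=\pm\,\E_{u\in U}\prod_{a\in S}g_a(x+s_a(u)-s_i(u)),
\]
where $i\notin S$, $|S|\le j$, and $|g_a|\le1+\nu^{(a)}$. Although $\|f^{(i)}\|_2$ is unbounded, dual functions cannot distinguish $f^{(i)}$ from a function of bounded norm.

\begin{lemma}\label{lem:model}
Let $j\ge1$, $t=2^{j+1}-2$, and $r>(2j+1)2^t$. Let $\eps>0$, and let $\theta_0$ be small enough. For each $i\in[k]$ there is an $F_i\colon G\to\mathbb{R}$ with $\|F_i\|_2^2\le2^{t+1}+\eps$ such that, uniformly over dual functions $D$ of order $j$ at $i$,
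\[
\langle f^{(i)}-F_i,D\rangle=o(1).
\]
Moreover, for $R\ge1$ the truncation $F_i^R:=\max(-R,\min(R,F_i))$ satisfies
\begin{equation}\label{eq:trunc}
\langle f^{(i)}-F_i^R,D\rangle=O(1/R)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $a=2^{t+1}+\eps$. By \eqref{eq:major}, there is a majorant $\nu_*$ of level $\theta<2^{-t}$ with $f^{(i)}\le(a-\eps/2)\nu_*^{(i)}$.

Let $D,D'$ be dual functions with index sets $S,S'$. Apply Lemma \ref{lem:cs} with $R_1=S$, $R_2=S'$, and the words $(i,i)$, $(b,i)$ for $b\in S$, and $(i,b)$ for $b\in S'$. It gives $\langle\nu_*^{(i)}-1,DD'\rangle=o(1)$. Consequently $\langle\nu_*^{(i)},\phi^2\rangle=\|\phi\|_2^2+o(1)$, uniformly for $\phi$ in the convex hull $\mathcal D$ of the dual functions. By Cauchy--Schwarz,
\[
\langle f^{(i)},\phi\rangle\le\big(\E f^{(i)}\big)^{1/2}\langle f^{(i)},\phi^2\rangle^{1/2}\le\sqrt a\,\|\phi\|_2+o(1).
\]
The set $\mathcal D$ is compact and convex, so the minimax theorem gives
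\[
\min_{\|F\|_2^2\le a}\ \max_{\phi\in\mathcal D}\ \langle f^{(i)}-F,\phi\rangle=\max_{\phi\in\mathcal D}\big(\langle f^{(i)},\phi\rangle-\sqrt a\,\|\phi\|_2\big)\le o(1).
\]
Since $\mathcal D=-\mathcal D$, this proves the first claim.

Next, $|D|$ is at most the dual function formed from the functions $1+\nu^{(b)}$, $b\in S$. By \eqref{eq:conc}, the latter differs from $2^{|S|}$ by $o(1)$ in $L^2$. Hence $|\langle g,D\rangle|\le2^j\|g\|_1+o(1)\|g\|_2$ for every $g$. Take $g=F_i-F_i^R$, for which $\|g\|_1\le a/R$ and $\|g\|_2^2\le a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
Fix $0<\eps<1$ and take the $F_i$ from Lemma \ref{lem:model}. For $T\subseteq[k]$ with $|T|=j-1$, define the positive functional
\[
\E_T[\Phi]:=\E_{x,u}\,\Phi(x,u)\prod_{l\in T}f^{(l)}(x+s_l(u)).
\]
Inside $\E_T$, a function on $G$ with index $i$ is evaluated at $x+s_i(u)$. If $i\notin T$ and $g_i$ is bounded by a fixed constant, then
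\begin{equation}\label{eq:diag}
\E_T[g_i^2]\le(4j-4+\eps)^{j-1}\|g_i\|_2^2+o(1).
\end{equation}
For $j=1$ this is trivial. For $j\ge2$, use \eqref{eq:major} to bound each $f^{(l)}$ by $4j-4+\eps$ times a majorant of level less than $1/(2j-2)$, and apply \eqref{eq:conc}.

We now choose a truncation height. Let $J\ge2$ be a fixed integer and put $R_s=J^{2^s}$. At each point, the increments $F_i^{R_{s+1}}-F_i^{R_s}$ have the same sign, and their sum has modulus at most $|F_i|$. So $\sum_s\|F_i^{R_{s+1}}-F_i^{R_s}\|_2^2\le\|F_i\|_2^2$. Hence there is an $s<J$ such that, with $R=R_s$, $g_i=F_i^R$, and $g_i'=F_i^{R^2}$,
\begin{equation}\label{eq:pigeon}
\|g_i'-g_i\|_2\ll J^{-1/2}\qquad\text{for all }i\in[k].
\end{equation}

Let $i,l\notin T$ be distinct. Applying \eqref{eq:trunc} at $i$ gives
\begin{align*}
\E_T[g_i]&=\rho(T\cup\{i\})+O(1/J)+o(1),\\
\E_T[g_if^{(l)}]&=\rho(T\cup\{i,l\})+O(1/J)+o(1).
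\end{align*}
Since $|g_i|\le R$, applying \eqref{eq:trunc} at $l$ with height $R^2$ gives
\[
\E_T[g_ig_l']=\E_T[g_if^{(l)}]+O(1/J)+o(1).
\]
By Cauchy--Schwarz, \eqref{eq:diag}, and \eqref{eq:pigeon}, we also have $\E_T[g_i(g_l'-g_l)]=O(J^{-1/2})+o(1)$. Therefore
\[
\E_T[g_ig_l]=\rho(T\cup\{i,l\})+O(J^{-1/2})+o(1).
\]

Put $\Sigma_T=\sum_{i\notin T}g_i$, and let a bar denote the average over $T$. By Cauchy--Schwarz,
\[
\Big(\overline{\E_T[\Sigma_T]}\Big)^2\le\overline{\E_T[1]}\cdot\overline{\E_T[\Sigma_T^2]} .
\]
Insert the estimates above, using \eqref{eq:diag} for the diagonal terms, and divide by $k-j+1$. We obtain
\[
(k-j+1)\rho_j^2\le\rho_{j-1}\Big((k-j)\rho_{j+1}+(4j-4+\eps)^{j-1}\big(2^{2^{j+1}-1}+\eps\big)\Big)+O_\eps(J^{-1/2})+o(1).
\]
Let $J\to\infty$, and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maynard}]
Rescale the simplex by $1/4$ and approximate in $L^2$. This gives a finite sum $F(t)=\sum_n\prod_iF_{n,i}(t_i)$ with
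\[
c_0:=\sum_iJ_i(F)-(m-1)I(F)>0,
\]
where the $F_{n,i}$ are smooth and each product is supported in a closed box inside the open simplex $\{t_i>0,\ \sum t_i<1/4\}$. Choose $\chi_{n,i}$ with $\chi_{n,i}(t)=\int_t^\infty F_{n,i}$ for $t\ge0$.

Given $(x,u)$, let $\alpha_i$ be $v+h_i$ plus the representative in $\CC$ of $x+s_i(u)$. Define Maynard's weight
\[
\lambda:=B^k\Big(\sum_n\prod_i\beta_{\chi_{n,i}}(\alpha_i)\Big)^2 .
\]
Expanded, this is a sum of products of $k$ sieve weights of total level less than $1/2$. Lemma \ref{lem:forms} gives $\E\lambda=I(F)+o(1)$.

If $\alpha_i$ is prime, then $\beta_{\chi_{n,i}}(\alpha_i)=\chi_{n,i}(0)$. Hence
\[
\E\big[1_{\alpha_i\text{ prime}}\,\lambda\big]=\sum_{n,n'}\chi_{n,i}(0)\chi_{n',i}(0)\langle f^{(i)},W_{n,n'}\rangle,
\]
where $W_{n,n'}$ is the function $W$ of \eqref{eq:conc} formed from the weights $B\beta_{\chi_{n,a}}\beta_{\chi_{n',a}}$, $a\ne i$. Since $f^{(i)}\ll\nu^{(i)}$, Cauchy--Schwarz and \eqref{eq:conc} let us replace $W_{n,n'}$ by the constant $\prod_{a\ne i}\int F_{n,a}F_{n',a}$. The sum is therefore $J_i(F)+o(1)$. If $P$ is the number of prime $\alpha_i$, we conclude that
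\[
k\,\E[1_{P\ge m}\lambda]\ge\E[(P-m+1)\lambda]=c_0+o(1).
\]

By Lemma \ref{lem:fixed}(i) and (iii), the pairs $(x,u)$ for which some $\alpha_i$ has a prime factor of norm at most $X^\delta$ contribute $O(\delta^2)+o(1)$ to $\E\lambda$. Fix $\delta$ so small that the term $O(\delta^2)$ is at most $c_0/2k$, and take $\theta_0\le\delta$. For the remaining pairs, each $\alpha_i$ has boundedly many divisors, so $\lambda\ll B^k$, and also $\nu(\alpha_i)\gg B$. It follows that
\begin{equation}\label{eq:almost}
\sum_{|S|=m}\E\Big[\prod_{i\in S}f(\alpha_i)\prod_{i\notin S}\nu(\alpha_i)\Big]\ge c_1-o(1)
\end{equation}
for some $c_1=c_1(K,k,m)>0$.

We now delete the factors $\nu(\alpha_i)$ one at a time. Each deletion changes the average by $o(1)$, by Lemma \ref{lem:cs} with $n=1$, $R_1=S$, $\nu_*=\nu$, and $t=2^m-1$. The left side of \eqref{eq:almost} is therefore $\binom km\rho_m+o(1)$.
\end{proof}

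\subsection{Final assembly of theorems}\label{subsec:final}

The set $A(X)$ is covered by $O((\log X)^r)$ boxes
\begin{equation}\label{eq:boxes}
\{\alpha:|\sigma\alpha|\le2^{e_\sigma}\text{ for all }\sigma\},\qquad e_\sigma=e_{\bar\sigma}\in\mathbb{Z}_{\ge0},\quad\prod_\sigma2^{e_\sigma}\asymp X .
\end{equation}
A suitable unit carries each box into a region where all conjugates are $O(X^{1/d})$. So each box contains $O(X)$ integers. Elements of $A(X)$ with a conjugate smaller than $Z^2$ are covered by $O((\log X)^{r-1/2})$ of the boxes.

\begin{lemma}\label{lem:count}
Let $m\le k$ and $\rho>0$. Suppose that $\liminf_{X\to\infty}\rho_m\ge\rho$ for every cell. Then
\[
\liminf_{X\to\infty}\ \frac{|\w|B^m}{|A(X)|}\binom km^{-1}\sum_{\substack{S\subseteq\HH\\|S|=m}}\pi(X;S;\w,v)\ge\rho .
\]
\end{lemma}

\begin{proof}
The usual construction from the unit theorem gives a bounded, Jordan measurable fundamental domain $\mathcal F$ for $\Gamma$ acting on $\{y\in K\otimes\mathbb{R}:0<|\mathrm Ny|\le1\}$. Let $V$ be the number of integers in $X^{1/d}\mathcal F$. For large $X$, every $\alpha\in A(X)$ whose conjugates all have modulus at least $Z^2$ equals $y/u$, with $y\in X^{1/d}\mathcal F$ and $u\in U$. Hence $\limsup|A(X)|/(V|U|)\le1$.

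Fix $\eps>0$. Take $\tau$ small, and choose finitely many disjoint translates of $\tau\Pi$ whose closures lie in the interior of $\mathcal F$ and which fill a proportion at least $1-\eps$ of its volume. For large $X$, the corresponding cells together have at least $(1-2\eps)V/|\w|$ elements $x$, and each satisfies $x+v\in X^{1/d}\mathcal F$.

The map $(x,u)\mapsto\alpha=(x+v)/u$ is then injective. We have $\alpha\equiv v\pmod\w$. All conjugates of $\alpha$ have modulus greater than $1$ and $|\mathrm N\alpha|\le X$, so $\alpha\in A(X)$. Finally, $\alpha+h_i$ is prime exactly when $x+v+uh_i$ is. Wraparound changes $\rho_m$ by $O_*(B^m/Z)$, which tends to $0$. Sum over the cells and let $\eps\to0$.
\end{proof}

This argument also confirms that $|A(X)|\asymp X(\log X)^r$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the lower bound we may assume $k=k_0(m)$. Take $w$ large enough that $\w$ is divisible by every prime dividing a nonzero difference $h_i-h_j$. By Lemma \ref{lem:count}, it is enough to show that $\rho_m\ge c-o(1)$ with $c>0$, since we may then fix one large $w$.

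If $r>12$, Proposition \ref{prop:convex} with $j=1$ gives
\[
\rho_2\ge\frac{k-8}{k-1}-o(1),
\]
and $k=9$ suffices for $m=2$. If $r>320$ and $k\ge9$, the case $j=2$ then gives
\[
(k-2)\rho_3\ge\frac{(k-8)^2}{k-1}-512-o(1).
\]
Since $519^2=269361>269312=512\cdot526$, the value $k=527$ suffices for $m=3$.

For $m\ge4$, let $k_0(m)$ be the least $k$ with $M_k>4(m-1)$, and apply Proposition \ref{prop:maynard}. Polymath \cite{Polymath} proved that $M_k\ge\log k-O(1)$, so $k_0(m)\ll e^{4m}$.

For the upper bound, fix an $m$-element subset $S$ of $\HH$ and one of the boxes \eqref{eq:boxes}. After multiplying by a unit $u$, we must count integers $y$ with conjugates $O(X^{1/d})$ such that $y+uh$ is prime for all $h\in S$. Those $y$ for which one of these primes has norm at most $X^{1/10}$ number $O(X^{1/10}(\log X)^r)$. The others avoid $m$ classes modulo each prime of norm at most $X^{1/10}$ that divides no nonzero difference $h_i-h_j$. Selberg's upper bound sieve \cite{HR}, with the lattice point count used in Lemma \ref{lem:fixed}, bounds their number by $O_{K,\HH}(X/(\log X)^m)$, uniformly in $u$. Now sum over the boxes and over $S$.
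\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By enlarging $C_m$, we may assume that $k$ is large in terms of $m$. Proposition \ref{prop:convex} applies for $1\le j<m$. Take $w$ so large that its error terms, and the error in $\rho_1=1+o(1)$, are less than $1/k$ for large $X$. We claim that for $1\le j\le m$,
\[
\rho_j\ge(1-O_m(1/k))\rho_{j-1},\qquad\text{and hence}\qquad\rho_j\ge1-O_m(1/k)\ge\tfrac12 .
\]
This holds for $j=1$. If it holds up to some $j<m$, then
\[
\rho_{j+1}\ge\frac{\rho_j^2}{\rho_{j-1}}-O_m(1/k)\ge(1-O_m(1/k))\rho_j .
\]
So $\rho_m\ge1-O_m(1/k)$, and Lemma \ref{lem:count} completes the proof.
\end{proof}

\begin{remark}
This proof used only that $\HH$ is regular and that the $v+h_i$ are coprime to $\w$. For such $\HH$ and $v$, the inequality of Theorem \ref{thm:sharp} holds for large $X$ as soon as $w\ge w_0(K,k,m)$.
\end{remark}

\section{Applications}\label{sec:app}

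\subsection{Three primes in a bounded region}

\begin{proof}[Proof of Corollary \ref{cor:triples}]
The $527$ rational primes from $541$ to $4639$ all exceed $527$, so they form an admissible tuple in $\mathbb{Z}$. Its diameter is $4098$. A tuple admissible in $\mathbb{Z}$ is admissible in every $\OK$ \cite[Lemma 3.1]{CHLPT}. Since $r\ge d/2-1\ge321$, Theorem \ref{thm:main} applies with $m=3$.
\end{proof}

\subsection{The Poisson lower bound}

\begin{proof}[Proof of Corollary \ref{cor:poisson}]
We may assume $\eps<1$. Fix $k\ge m$ with $C_m/k<\eps/4$. For a class $v$ modulo $\w$, let $\mathcal B_v$ be the set of $h\in\mathcal B$ with $v+h$ coprime to $\w$. Then $|\mathcal B_v|\sim|\mathcal B|\varphi(\w)/|\w|$ as $Y\to\infty$.

Choose distinct $h,h'\in\mathcal B_v$ at random, and let $\p\nmid\w$. The probability that $\p\mid h-h'$ tends to $1/|\p|$ as $Y\to\infty$. It is also $O_w(1/|\p|)$ uniformly in $Y$, because $\p$ has $O(Y^d/|\p|)$ nonzero elements with all conjugates at most $2Y$. By dominated convergence,
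\[
\E\,\Psi(h-h')\longrightarrow\sum_{\p\nmid\w}\frac{\psi(\p)}{|\p|}\ll w^{-3/4}.
\]
By Markov's inequality, for large $Y$ a random $k$-element subset of $\mathcal B_v$ is regular with probability $1-O(w^{-1/4})$. Fix $w\ge w_0(K,k,m)$ so that this probability exceeds $1-\eps/4$.

Apply the final remark of Section \ref{subsec:final} to each regular subset, and average over all $k$-element subsets of $\mathcal B_v$. For large $X$ we obtain
\[
\sum_{\substack{S\subseteq\mathcal B_v\\|S|=m}}\pi(X;S;\w,v)\ge\Big(1-\frac\eps2\Big)\binom{|\mathcal B_v|}{m}\frac{|A(X)|}{|\w|B^m}\ge\frac{1-\eps}{m!}\cdot\frac{|A(X)|}{|\w|}\Big(\frac{|\mathcal B|}{c_K\log X}\Big)^m ,
\]
provided $Y$ is large. Summing over the $|\w|$ classes $v$ gives the corollary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CHLPT} A.~Castillo, C.~Hall, R.~J. Lemke Oliver, P.~Pollack, and L.~Thompson. Bounded gaps between primes in number fields and function fields. \emph{Proc. Amer. Math. Soc.}, 143:2841--2856, 2015.

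\bibitem{CFZ} D.~Conlon, J.~Fox, and Y.~Zhao. A relative Szemer\'edi theorem. \emph{Geom. Funct. Anal.}, 25:733--762, 2015.

\bibitem{Gallagher} P.~X. Gallagher. On the distribution of primes in short intervals. \emph{Mathematika}, 23:4--9, 1976.

\bibitem{Gowers} W.~T. Gowers. Decompositions, approximate structure, transference, and the Hahn--Banach theorem. \emph{Bull. Lond. Math. Soc.}, 42:573--606, 2010.

\bibitem{GT} B.~Green and T.~Tao. The primes contain arbitrarily long arithmetic progressions. \emph{Ann. of Math. (2)}, 167:481--547, 2008.

\bibitem{HR} H.~Halberstam and H.-E. Richert. \emph{Sieve Methods}. Academic Press, 1974.

\bibitem{Kai} W.~Kai. Notes on Mitsui's Prime Number Theorem with Siegel zeros. arXiv:2209.11816.

\bibitem{KMMSY} W.~Kai, M.~Mimura, A.~Munemasa, S.~Seki, and K.~Yoshino. Constellations in prime elements of number fields. arXiv:2012.15669.

\bibitem{Lewulis} P.~Lewulis. Clusters of primes revisited. arXiv:2610.41113.

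\bibitem{Maynard} J.~Maynard. Small gaps between primes. \emph{Ann. of Math. (2)}, 181:383--413, 2015.

\bibitem{MaynardDense} J.~Maynard. Dense clusters of primes in subsets. \emph{Compos. Math.}, 152:1517--1554, 2016.

\bibitem{Mitsui} T.~Mitsui. Generalized prime number theorem. \emph{Jap. J. Math.}, 26:1--42, 1956.

\bibitem{Pintz} J.~Pintz. On the ratio of consecutive gaps between primes. In \emph{Analytic Number Theory}. Springer, 2015.

\bibitem{Polymath} D.~H.~J. Polymath. Variants of the Selberg sieve, and bounded intervals containing many primes. \emph{Res. Math. Sci.}, 1:Art.~12, 2014.

\bibitem{RTTV} O.~Reingold, L.~Trevisan, M.~Tulsiani, and S.~Vadhan. Dense subsets of pseudorandom sets. In \emph{Proc. 49th IEEE FOCS}, pages 76--85, 2008.

\bibitem{Romanoff} N.~P. Romanoff. \"Uber einige S\"atze der additiven Zahlentheorie. \emph{Math. Ann.}, 109:668--678, 1934.

\bibitem{SS} W.~Sawin and M.~Shusterman. On the Chowla and twin primes conjectures over $\mathbb{F}_q[T]$. \emph{Ann. of Math. (2)}, 196:457--506, 2022.

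\bibitem{Shao} X.~Shao. Narrow arithmetic progressions in the primes. arXiv:1509.04955.

\bibitem{Shiu} D.~Shiu. Admissible sets of integers in imaginary quadratic fields of class number 1. arXiv:2610.34556.

\bibitem{Stadlmann} J.~Stadlmann. Bounded gaps between primes. arXiv:2608.31126.

\bibitem{TZ} T.~Tao and T.~Ziegler. Narrow progressions in the primes. In \emph{Analytic Number Theory}. Springer, 2015.

\bibitem{Vatwani} A.~Vatwani. Bounded gaps between Gaussian primes. \emph{J. Number Theory}, 171:449--473, 2017.

\bibitem{Zhang} Y.~Zhang. Bounded gaps between primes. \emph{Ann. of Math. (2)}, 179:1121--1174, 2014.

\end{thebibliography}

\end{document}
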